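\documentclass[12pt]{amsart}
\usepackage{amssymb}

\def\eps{{\varepsilon}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\bbH{\mathbb{H}}
\def\bbI{\mathbb{I}}
\def\bc{\mathbf{c}}
\def\bG{\mathbf{G}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cT{\mathcal{T}}
\def\Lip{{\rm Lip}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Jac}{Jac}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Renewal theorems for partially hyperbolic systems]{Local limit and renewal theorems for partially hyperbolic systems.}
\author{Claude}
\date{Autonomous unpublished manuscript}

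\begin{document}
\maketitle

\section{Introduction}

A system with an infinite invariant measure is {\em Krickeberg mixing} \cite{Kr} if the correlations of nice sets, multiplied by a common normalizing factor, converge to the products of their measures. There are two basic ways to build such a system from a probability preserving map $f$ and a function $\tau$. One is the skew product with fiber $\R^d$, and the other is the special flow under a non-integrable roof. In both cases mixing is a question about the probability that an ergodic sum of $\tau$ falls into a set of unit size. For independent summands it is answered by the local limit theorem and by the renewal theorems of \cite{GL, CD}. Dynamical renewal theorems are proved in \cite{MT1, G, MT2}. Dolgopyat and N\'andori \cite{DN} showed that mixing of the special flow follows from a local limit theorem and a large deviation bound for the base, and suggested that this route could lead to more complicated systems.

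The main obstacle on this route is the local limit theorem itself. Its dynamical proofs, from \cite{GH, AD} to the recent paper \cite{MPT}, use a transfer operator with a spectral gap, for $f$ or for an induced map. No such operator is available for most systems with neutral directions. For them, the central limit theorem is known in considerable generality \cite{Le, D, GS, BG}, in some cases with the Berry--Esseen rate \cite{LP}. However, as far as we know, the local limit theorem was open even for ergodic toral automorphisms with an eigenvalue of modulus one, and so was the infinite measure renewal theorem over such maps.

In this paper we prove both theorems for partially hyperbolic diffeomorphisms with polynomial growth in the center direction. The only statistical hypothesis on the map is superpolynomial decay of correlations. Some consequences are the following.
\begin{itemize}
\item For every ergodic toral automorphism, every H\"older function with values in $\R^d$ and non-degenerate covariance satisfies the mixing local limit theorem.
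\item For accessible systems, such as partially hyperbolic translations on compact quotients of simple Lie groups of any rank, such a function satisfies this theorem if and only if it is aperiodic.
\item For every ergodic automorphism of a torus or a nilmanifold, and for the above translations, a roof with a power singularity at a typical point satisfies the stable local limit theorem for each tail index $\alpha\in(0,1)$. The special flow is Krickeberg mixing in the whole Garsia--Lamperti range $\alpha>\frac12$.
\item For explicit roofs over non-hyperbolic toral automorphisms, the special flow is Krickeberg mixing for all $\alpha\in(0,1)$.
\end{itemize}

In Section \ref{ScAbs} we state the general theorems and reduce them to three propositions, which are proved in Section \ref{ScTools}. The general theorems involve an irreducibility condition, which takes the place of the non-lattice assumption. We check it for accessible systems in Section \ref{ScAcc} and for affine maps in Section \ref{ScAff}. For unbounded roofs we verify it only in the affine case, and we do not decide whether the flow is mixing for point singularities with $\alpha\le\frac12$.

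Our proof has two parts. First, an induction on scales carries the global limit theorem down to windows of large but fixed size. Inductions of this type were used for Berry--Esseen bounds \cite{Bo, Ri} and for random walks in random environment \cite{DG}. The additional ingredient here, which allows heavy tails, is that rare events stay rare when the sum is pinned to a window (Lemma \ref{LmRare}). Second, the remaining microscopic structure is described by a bounded function which is invariant along stable leaves. An entropy argument in the spirit of \cite{BH} shows that it is also invariant along unstable leaves. At this point the geometric methods of \cite{V, KK, ASV} apply. Neither Markov partitions nor transfer operators are used.

\section{Abstract setting}
\label{ScAbs}
\subsection{Results.}
Let $f$ be a $C^2$ diffeomorphism of a closed connected Riemannian manifold $X$, preserving a probability measure $\mu$ with a smooth positive density. We write $x_j=f^jx$ and $\tau_n(x)=\sum_{j=0}^{n-1}\tau(x_j)$. The letters $C, A$ denote large constants, and $c,\theta$ denote constants in $(0,1)$. A quantity is $O(K^{-\infty})$ if it is $O(K^{-N})$ for every $N$. We use the maximum norm on $\R^d$, and $\|\cdot\|_\Lip$ includes the supremum norm.

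\begin{defn}
The map $f$ is {\em admissible} if there is a continuous invariant splitting $TX=E^u\oplus E^c\oplus E^s$ with $E^u,E^s\ne0$ such that for $n\geq1$
\begin{equation}\label{PH}
\|Df^n|E^s\|+\|Df^{-n}|E^u\|\le C\theta^n,\qquad \|Df^{\pm n}|E^c\|\le Cn^A,
\end{equation}
and if
\begin{equation}\label{Mix}
|\mu(F\cdot G\circ f^n)-\mu(F)\mu(G)|\le \|F\|_\Lip\|G\|_\Lip\, O(n^{-\infty}).
\end{equation}
\end{defn}

By approximation, \eqref{Mix} extends to every H\"older norm. Note that $f^{-1}$ is admissible together with $f$. The following maps are admissible:
\begin{itemize}
\item[(i)] ergodic automorphisms of tori and nilmanifolds \cite{GS};
\item[(ii)] translations $x\mapsto ax$ of a compact quotient $\bG/\Gamma$, where $\bG$ is a connected simple Lie group with finite center and ${\rm Ad}(a)$ has an eigenvalue off the unit circle \cite{KM};
\item[(iii)] time one maps of smooth contact Anosov flows \cite{Li}.
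\end{itemize}

We consider two classes of observables. We call $\tau:X\to\R^d$ {\em diffusive} if it is H\"older, $\mu(\tau)=0$, and the matrix $\Sigma=\sum_{j\in\Z}\mu(\tau\otimes\tau\circ f^j)$ is invertible. In this case we put $\alpha=2$ and $\rho\equiv1$, and we let $p$ be the centered Gaussian density with covariance $\Sigma$.

We call a real function $\tau$ with $\inf\tau>0$ {\em heavy tailed} of index $\alpha\in(0,1)$ if the following holds. There is a closed set $Z$ such that, with $\rho(x)=\min(1,\dist(x,Z))$,
\begin{equation}\label{Reg}
\begin{gathered}
\mu(\rho<r)\le Cr^c,\qquad |\tau|\le C\rho^{-A},\\
|\tau(x)-\tau(x')|\le C\rho(x)^{-A}\dist(x,x')^c\quad\text{if } \dist(x,x')\le\rho(x)/2.
\end{gathered}
\end{equation}
Moreover, for some $\bc>0$,
\begin{gather}
\label{Tail} \mu(\tau>t)=\bc\, t^{-\alpha}\left(1+O(t^{-c})\right),\\
\label{QI} \mu(\tau>t,\ \tau\circ f^j>t)\le Ct^{-\alpha-c}\quad\text{for } 1\le j\le t^c.
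\end{gather}
In this case $d=1$, and $p$ is the stable density on $(0,\infty)$ with Laplace transform $\exp(-\bc\,\Gamma(1-\alpha)\lambda^\alpha)$.

In both cases \eqref{Reg} holds, and we set
$$a_n=n^{1/\alpha},\qquad p_n(y)=a_n^{-d}p(y/a_n),\qquad \alpha_0=\min(\alpha,1).$$
Recall (see \cite{IL}) that $p_m*p_n=p_{m+n}$, that $p>0$ on $(0,\infty)^d$, and that
\begin{equation}\label{Dens}
p(y)+|\nabla p(y)|\le C(1+|y|)^{-d-\alpha_0}.
\end{equation}

Let $\hat f(x,u)=(fx,u+\tau(x))$ be the skew product on $X\times\R^d$. By \eqref{Reg} and the Borel--Cantelli lemma, for almost every $x$ the numbers $\rho(x_j)$ are positive and decay at most polynomially in $|j|$. For two such points put
$$
\Delta(x,x')=\begin{cases}
\sum_{j\ge0}\left(\tau(x_j)-\tau(x'_j)\right) & \text{if } x'\in W^s(x),\\
\sum_{j<0}\left(\tau(x'_j)-\tau(x_j)\right) & \text{if } x'\in W^u(x).
\end{cases}
$$
The $\hat f$-orbits of $(x,u)$ and $(x',u+\Delta(x,x'))$ approach each other exponentially fast, in the future and in the past respectively.

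\begin{defn}
A {\em profile} is a bounded measurable function $H$ on $X\times\R^d$ which is Lipschitz in the second variable, uniformly in the first. It is {\em $s$-invariant} if there is a set of full measure such that
$$H(x',u+\Delta(x,x'))=H(x,u)$$
for all $u$ and all $x,x'$ in this set lying on the same stable leaf. We define {\em $u$-invariance} in the same way. We say that $\tau$ is {\em irreducible} if each profile with both properties is constant almost everywhere.
\end{defn}

\begin{theorem}\label{ThLLT}
Let $f$ be admissible and let $\tau$ be diffusive or heavy tailed. Then
\begin{equation}\label{Anti}
\sup_y\mu(|\tau_n-y|\le1)\le Ca_n^{-d}.
\end{equation}
If $\tau$ is irreducible, then the mixing local limit theorem holds: for all $F,G\in C(X)$ and $\phi\in C_c(\R^d)$,
\begin{equation}\label{MLLT}
\lim_{n\to\infty}\sup_{y}\left|a_n^d\,\mu\big(F\cdot G\circ f^n\cdot\phi(\tau_n-y)\big)-p\Big(\frac{y}{a_n}\Big)\mu(F)\mu(G)\int\phi\right|=0.
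\end{equation}
\end{theorem}

\begin{remark}
In the diffusive case, \eqref{Anti} and \eqref{MLLT} show that $\hat f$ is Krickeberg mixing. Namely, $n^{d/2}\int\Phi\cdot\Psi\circ\hat f^n\to p(0)\int\Phi\int\Psi$ for all $\Phi,\Psi\in C_c(X\times\R^d)$.
\end{remark}

For heavy tailed $\tau$, let $g_t$ be the special flow over $f$ under $\tau$. It preserves the infinite measure $d\nu=d\mu\,ds$.

\begin{theorem}\label{ThRen}
Let $f$ be admissible and let $\tau$ be heavy tailed and irreducible. If $\alpha\le\frac12$, assume also that for each $\eps>0$ there is $Q$ such that
\begin{equation}\label{Local}
\mu(\tau_k\in[t,t+1])\le Qk^Q\,t^{-1-\alpha+\eps}\quad\text{for all } k,t\ge1.
\end{equation}
Let $\cA=U\times I$ and $\cB=V\times I'$ lie under the roof, where $I,I'$ are bounded intervals and $\mu(\partial U)=\mu(\partial V)=0$. Then
\begin{equation}\label{Krick}
\lim_{t\to\infty}t^{1-\alpha}\,\nu(\cA\cap g_{-t}\cB)=\frac{\sin\pi\alpha}{\pi\bc}\,\nu(\cA)\nu(\cB).
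\end{equation}
\end{theorem}

For $\alpha<\frac12$ some local assumption is needed even in the independent case \cite{GL, CD}. Since $Q$ is arbitrary, \eqref{Local} only concerns orbit segments whose length is a small power of $t$.

\subsection{Proofs.}
The next three statements are proved in Section \ref{ScTools}. None of them requires irreducibility.

\begin{proposition}\label{PrMeso}
There are $\gamma,\delta,A_1,m_0>0$ such that the following holds for $m\ge m_0$, with $w_n(y)=\min(1+|y|/a_n,\ a_n^\delta)$.

(a) $\mu(|\tau_n-y|\le1)\le Ca_n^{-d}/w_n(y)$ for all $n$ and $y$.

(b) For continuous $F\ge0$,
$$\limsup_{n\to\infty}\ \sup_y\ a_n^d\,\mu(F1_{|\tau_n-y|\le1})\le C\mu(F).$$

(c) For Lipschitz $G$,
$$\limsup_{n\to\infty}\ \sup_y\left|a_n^d\,\mu\big(G\circ f^n\cdot p_m(y-\tau_n)\big)-\mu(G)p(y/a_n)\right|\le C_Gm^{-\gamma}.$$

(d) Say that $x$ is {\em regular at $(k,K)$} if $\rho(x_{k-j})\ge\max(j,K)^{-A_1}$ for all $1\le j\le k$. Then
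$$\limsup_{n\to\infty}\ \sup_y\ a_n^d\,\mu\big(|\tau_n-y|\le1,\ x\text{ is not regular at }(n,m)\big)\le Cm^{-\gamma}.$$
\end{proposition}

\begin{proposition}\label{PrLD}
Let $\tau$ be heavy tailed. If $\alpha>\frac12$ or if \eqref{Local} holds, then for every $\delta'\in(0,\alpha)$
$$\sum_{k\le t^{\alpha-\delta'}}\mu(\tau_k\in[t,t+1])=o(t^{\alpha-1}).$$
\end{proposition}

\begin{proposition}\label{PrInv}
Every $s$-invariant profile is $u$-invariant.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{ThLLT}]
We refer to the parts of Proposition \ref{PrMeso} as (a)--(d). The bound \eqref{Anti} follows from (a), and it allows us to assume that $G$ and $\phi$ are Lipschitz. Take any sequence of times $n\to\infty$ and points $y_n$ such that $p(y_n/a_n)$ has a limit $p_*$. Put
$$H_n(x,u)=a_n^d\,G(x_n)\,\phi(u+\tau_n(x)-y_n).$$
By (a), the measures $H_n(\cdot,u)\mu$ are bounded and Lipschitz in $u$ in the total variation norm. After passing to a subsequence, they converge weakly for every $u$. By (b), the limits and their difference quotients in $u$ have bounded densities. Thus the limits have the form $H(\cdot,u)\mu$, where $H$ is a profile.

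We claim that $H$ is $s$-invariant. Fix a foliation box of $W^s$. Let $\mathbf M$ be the measure on pairs $(x,x')$ obtained by choosing a plaque according to $\mu$ and then two independent points according to the conditional measure. These conditional measures have jointly continuous densities. Let $\Delta_m(x,x')=\tau_m(x)-\tau_m(x')$.

Suppose that at least one of the two orbits satisfies $\rho\ge(j+1)^{-A_1}$ at all times $m\le j<n$. Then $\tau_n(x)-\tau_n(x')-\Delta_m=O(m^{-\infty})$ by \eqref{Reg}. Since also $G(x_n)-G(x_n')=O(\theta^n)$, we get
$$|H_n(x,u)-H_n(x',u+\Delta_m)|\le O(m^{-\infty})\,a_n^d\,1_{|u+\tau_n(x)-y_n|\le C}.$$
For the other pairs we estimate the two terms separately, using (d) for the map $f^{-1}$. Hence for every $L$
$$\limsup_{n\to\infty}\int_{|\Delta_m|\le L}\int_{|u|\le L}|H_n(x,u)-H_n(x',u+\Delta_m)|\,du\,d\mathbf M\le C_Lm^{-\gamma}.$$
The function $\Delta_m$ is continuous on an open set of full $\mathbf M$-measure. Integrate the above difference against a continuous function $\Theta(x,x',u)$ with $|\Theta|\le1$, compactly supported in the region where $(x,x')$ is in that open set, $|\Delta_m|<L$ and $|u|<L$. Each of the two resulting terms is the integral of $H_n$ against a fixed function from $C_c(X\times\R^d)$, so we may pass to the limit. Taking the supremum over $\Theta$, we obtain the same bound for $H$ on the region $|\Delta_m|<L$, $|u|<L$. Now let $m\to\infty$ and then $L\to\infty$. We find that $H(x,\cdot)=H(x',\cdot+\Delta(x,x'))$ for $\mathbf M$-almost every pair. Since $W^s$ is absolutely continuous, the claim follows.

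By Proposition \ref{PrInv} and irreducibility, $H$ equals a constant $h$. By dominated convergence,
$$h=\lim_n\iint H_n(x,u)p_m(u)\,du\,d\mu=\lim_n\int\phi(v)\,a_n^d\,\mu\big(G\circ f^n\cdot p_m(y_n+v-\tau_n)\big)dv.$$
By (c), the right hand side is $p_*\mu(G)\int\phi+O(m^{-\gamma})$. As $m$ is arbitrary, $\mu(FH_n(\cdot,0))\to p_*\mu(F)\mu(G)\int\phi$. This proves \eqref{MLLT}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThRen}]
We split according to the number of returns to the base, as in \cite{GL, DN}:
$$\nu(\cA\cap g_{-t}\cB)=\int_I\sum_k\mu\left(x\in U,\ x_k\in V,\ t+s-\tau_k(x)\in I'\right)ds.$$
By monotone approximation, \eqref{MLLT} applies to the indicators appearing here. Since $p_k(t)=t^{-1}p_{k/t^\alpha}(1)$ and $\sum_{k\ge\eps t^\alpha}a_k^{-1}\le C_\eps t^{\alpha-1}$, the terms with $k\ge\eps t^\alpha$ contribute
$$t^{\alpha-1}\left(\nu(\cA)\nu(\cB)\int_\eps^\infty p_r(1)\,dr+o(1)\right).$$
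The function $t\mapsto\int_0^\infty p_r(t)dr$ has Laplace transform $(\bc\,\Gamma(1-\alpha)\lambda^\alpha)^{-1}$. Hence it equals $t^{\alpha-1}\sin(\pi\alpha)/(\pi\bc)$.

If $t^{\alpha/(1+\delta)}\le k<\eps t^\alpha$, then $a_kw_k(t)\ge t$. By Proposition \ref{PrMeso}(a), each such term is $O(1/t)$, and together they give $O(\eps t^{\alpha-1})$. The remaining terms give $o(t^{\alpha-1})$ by Proposition \ref{PrLD}. Letting $\eps\to0$ completes the proof.
\end{proof}

\section{Tools.}
\label{ScTools}
\subsection{Quasi-independence.}
We use the standard facts that the invariant bundles are H\"older, that $W^u$ has H\"older holonomies, and that the conditional measures of $\mu$ on unstable plaques have jointly H\"older densities (see \cite{P}). The next lemma relies on the thickening argument of Margulis (cf.\ \cite{KM, D}).

\begin{lemma}\label{LmPairs}
There is a decomposition $\mu=\int\ell\,d\mathfrak m(\ell)$ into probability measures, each carried by an unstable disc of bounded diameter, with the following property. Fix $\eta\in(0,1]$ and let $l=\lceil K^\eta\rceil$. Then for every function $\Psi$ on $X^{3K+1}$ with $\|\Psi\|_\Lip\le1$ in the maximum metric,
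$$\ell\big(\Psi(x_l,\dots,x_{l+3K})\big)=\mu\big(\Psi(x_0,\dots,x_{3K})\big)+O(K^{-\infty}),$$
uniformly in $\ell$ and $\Psi$.
\end{lemma}

\begin{proof}
Cover $X$ by finitely many foliation boxes of $W^u$. Take a H\"older partition of unity $\psi_i=b_i/\sum_jb_j$, where $b_i$ is the product of a bump function along the plaques and a bump function on the transversal. For a plaque $P$ of the $i$-th box, let $\ell_{i,P}$ be the conditional measure of $\psi_i\mu$ on $P$. The transversal factor cancels in the normalization. So $\ell_{i,P}$ makes sense for every $P$, and its density is jointly H\"older and vanishes near $\partial P$. This is our decomposition.

We first show that for plaques $P,P'$ at distance $r$, and for $\Phi=\Phi(x_0,\dots,x_n)$ with $\|\Phi\|_\Lip\le1$,
\begin{equation}\label{Near}
|\ell_{i,P}(\Phi)-\ell_{i,P'}(\Phi)|\le Cn^Cr^c.
\end{equation}
We may assume that the right hand side is small. Fix a smooth distribution $E$ close to $E^{cs}=E^c\oplus E^s$, and let $D(x)$ be the exponential image of a ball of small fixed radius in $E(x)$. Let $x\in P$ lie near the support of $\ell_{i,P}$. By \eqref{PH}, the tangent spaces of $f^{-j}D(x_n)$ stay close to $E^{cs}$ for all $j\ge 0$. Therefore each $f^j$, $j\le n$, expands the disc $f^{-n}D(x_n)$ by at most $Cn^A$. So this disc has inner radius at least $cn^{-A}$ around $x$. It meets $P'$ at a point $h(x)$ with
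$$\dist(f^jx,f^jh(x))\le Cn^Ar\quad\text{for }0\le j\le n.$$
The discs $D(\cdot)$ foliate a tubular neighborhood of any local unstable leaf. Hence $h$ is injective, and $f^nhf^{-n}$ has Jacobian $1+O((n^Ar)^c)$. As $\log\Jac(f|E^u)$ is H\"older, $h$ has Jacobian $1+O(n(n^Ar)^c)$. Thus $h_*\ell_{i,P}$ and $\ell_{i,P'}$ differ by $O(n^Cr^c)$ in total variation, and \eqref{Near} follows.

Now regard $\Psi$ as a function of $x_0$, and let $n=l+3K$ and $r=K^{-N}$. Average $\ell$ over the plaques at distance at most $r$, using a bump function. This gives a probability measure $w\mu$, where $w$ has H\"older norm $O(r^{-C})$. By \eqref{Near},
$$\ell(\Psi\circ f^l)=\mu(w\circ f^{-l'}\cdot\Psi\circ f^{l-l'})+O(n^Cr^c),\qquad l'=\lfloor l/2\rfloor.$$
The function $w\circ f^{-l'}$ oscillates by $O(r^{-C}\theta^{cl})$ on unstable plaques. Up to an error of this size we can therefore replace $\Psi\circ f^{l-l'}$ by
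$$\bar\Psi(x)=\sum_i\psi_i(x)\,\ell_{i,P(x)}(\Psi\circ f^{l-l'}).$$
We have $\mu(\bar\Psi)=\mu(\Psi)$, and the H\"older norm of $\bar\Psi$ is $O(n^C)$ by \eqref{Near}. By \eqref{Mix}, the total error is $O(n^Cr^c)+r^{-C}n^CO(l^{-\infty})$. Since $N$ is arbitrary, the lemma follows.
\end{proof}

We shall use the lemma in the form of a coupling. Given $k$ and $K$, sample $\ell$ from $\mathfrak m$. Then sample $x$ and $x^-$ independently, so that their images under $f^{k+l}$ have law $\ell$. By Kantorovich duality, we can couple $x$, conditionally on $\ell$ and independently of $x^-$, with a point $x^+$ of law $\mu$. We get three points of law $\mu$ with the following properties.
\begin{itemize}
\item[(C1)] $x^-$ and $x^+$ are independent.
\item[(C2)] $\dist(x_j,x_j^-)\le C\theta^{k+l-j}$ for $j\le k+l$.
\item[(C3)] Given $x^-$, with probability $1-O(K^{-\infty})$ we have $\dist(x_j,x^+_j)=O(K^{-\infty})$ for all $k+2l\le j\le k+3K$.
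\end{itemize}
We call this a {\em cut at $(k,K)$}, and we say that it {\em succeeds} if the event in (C3) occurs. Cutting at most $K$ times in turn gives one more property.
\begin{itemize}
\item[(C4)] Consider subintervals of an interval of length $K$, separated by gaps of at least $2l$ integers. The corresponding orbit segments can be coupled with independent segments having the same laws, so that with probability $1-O(K^{-\infty})$ all distances are $O(K^{-\infty})$.
\end{itemize}

Next we fix some constants. From now on all scales $K$ are large. Let $B=(d+2)/\alpha$. By \eqref{Reg} we can choose $A_1>1$ so that
\begin{equation}\label{A1}
\sum_{j\ge1}\mu\left(\rho<2\max(j,K)^{-A_1}\right)=O(K^{-B}).
\end{equation}
We then choose $A_2>A_1$ with the following property.
\begin{itemize}
\item[(S)] If $\rho(x_j)\ge(2K)^{-A_1}$ on a set of at most $3K$ times, then $\sum|\tau(x_j)|\le K^{A_2}$ over this set. Moreover, $\sum\tau(x_j)$ changes by at most $1$ when each $x_j$ is moved by at most $K^{-A_2}$.
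\end{itemize}
Also, (C2) and \eqref{Reg} show that for a cut at $(k',K)$ with $k-2K\le k'\le k$,
\begin{equation}\label{Past}
|\tau_{k'}(x)-\tau_{k'}(x^-)|\le1\quad\text{if $x$ or $x^-$ is regular at $(k,K)$.}
\end{equation}

A cut gives no control over the $2l$ terms between the two pieces. To handle them, given $\eps\in(0,1)$, let $\eps_1=\eps/(A+2)$ and take any $\eta\le c\eps_1/2$, where $A$ and $c$ are the constants in \eqref{Reg}. A {\em window} of scale $K$ is a set of $2l$ consecutive times. It is {\em clean} if $\rho(x_j)\ge K^{-\eps_1}$ on it, and {\em dirty} otherwise.
\begin{itemize}
\item[(W1)] On a clean window $\sum|\tau(x_j)|\le K^\eps$.
\item[(W2)] A given window is dirty with probability $O(K^{-c\eps_1/2})$.
\item[(W3)] There is $J=J(\eps)$ such that $J$ windows, separated as in (C4), are all dirty with probability $O(K^{-B})$.
\end{itemize}
The first two facts follow from \eqref{Reg}, and the third follows from (W2) and (C4). The bounds (W2) and (W3) remain true if the threshold $K^{-\eps_1}$ is multiplied by a constant.

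\subsection{Global limit theorem.}
\begin{lemma}\label{LmGlobal}
There is $c_1>0$ such that for Lipschitz $F$, $G$ and $\phi$
$$\left|\mu\big(F\cdot G\circ f^m\cdot\phi(\tau_m/a_m)\big)-\mu(F)\mu(G)\int\phi p\right|\le C_{F,G}\,m^{-c_1}\|\phi\|_\Lip.$$
\end{lemma}

\begin{proof}
By (W1) and (W2) with $\eps=\frac14$, we may drop a window at each end of the sum. By (C4) it then suffices to treat $F=G=1$. Divide $[0,m)$ into blocks of length about $b=m^\sigma$, separated by gaps of length about $2m^{\sigma/2}$. By (C4), \eqref{A1} and (S), we may regard the blocks as independent.

In the diffusive case take $\sigma=\frac14$. By \eqref{Mix}, the sum over the gaps has variance $O(m^{7/8})$, and a block sum has covariance $b\Sigma+O(1)$. Since $\tau$ is bounded, the third absolute moment of a block sum is $O(b^2)$. Lindeberg's replacement argument gives a power rate for $\phi\in C^3$, and mollification extends it to Lipschitz $\phi$.

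In the heavy tailed case take $\sigma$ small, and call a term large if it exceeds $t=a_mm^{-\sigma/4}$. The other terms have total mean $O(mt^{1-\alpha})=O(a_mm^{-\sigma(1-\alpha)/4})$. A large term occurs in some gap with probability $O(m^{1-\sigma/2}t^{-\alpha})=O(m^{-\sigma/4})$. By \eqref{QI}, the law of the sum of the large terms of one block, restricted to $(0,\infty)$, equals $b\,\mu(\tau\in\cdot\,,\tau>t)$ up to $O(b^2t^{-\alpha-c})$ in total variation. These errors add up to $O(mbt^{-\alpha-c})$, which is a negative power of $m$.

The same estimates hold for independent copies of $\tau$, so we are reduced to the independent case. There \eqref{Tail} gives
$$\mu(e^{i\xi\tau})=1-\bc\,\Gamma(1-\alpha)(-i\xi)^\alpha+O(|\xi|^{\alpha+c}),$$
and a power rate follows from Esseen's smoothing inequality \cite{IL}.
\end{proof}

\subsection{Anticoncentration.}
Here we prove Proposition \ref{PrMeso}. A small $\delta>0$, and after it a large $m_0$, will be chosen below. Let $R=a_{m_0}$. Fix a Lipschitz function $F$ with $0\le F\le1$, and put
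$$b_k=\sup_y\ a_k^d\,w_k(y)\,R^{-d}\mu(F1_{|\tau_k-y|\le R}),\qquad N_n=a_n^{-1}+\max_{n/2\le k\le n}b_k.$$
Fix $y$, fix $n$ large depending on $F$ and $m_0$, and write $\cN=N_n/(a_n^dw_n(y))$. {\em Until $m_0$ is chosen, the constants $C$ do not depend on $F$ or $m_0$.} For a function $g$ on $\R^d$ let
$$\|g\|=\int\sup_{|r|\le R}|g(z+r)|\,(1+|z|)^\delta\,dz.$$
Since $w_n(y)\le2(1+|z|)^\delta w_n(y-z)$, we have
\begin{equation}\label{Norm1}
\mu\big(F\,|g(y-\tau_k)|\big)\le C\|g\|\,\cN\quad\text{for } n/2\le k\le n.
\end{equation}
A cube of radius $R+r_0$, $r_0\ge1$, is covered by $Cr_0^d$ cubes of radius $R$ whose centers are within $2r_0$ of its center. Hence
\begin{equation}\label{Norm2}
\Big\|\sup_{|r|\le r_0}|g(\cdot-s-r)|\Big\|\le Cr_0^{d+1}(1+|s|)^\delta\|g\|.
\end{equation}
Note also that $\sup|g|\le\|g\|$ and $n^{-B}\le n^{-1/4}\cN$. For a cut at a time $k\ge n/2$, (C2) gives $|F(x)-F(x^-)|\le n^{-B}$. So we may interchange $F(x)$ and $F(x^-)$ in the estimates below.

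Let $\sigma\in(0,\frac12]$. We say that a set $\cE$ is {\em $\sigma$-rare at $(k,K)$} if its enlargement
$$\cE^*=\left\{x':\ \text{for some }x\in\cE,\ \dist(x_j,x'_j)\le K^{-A_2}\text{ for all }|j-k|\le K\right\}$$
has measure $O(K^{-\sigma})$.

\begin{lemma}\label{LmRare}
Given $\sigma$, the following holds if $\delta$ is small enough. Let $m_0\le m\le n/10$ and $3n/4\le k\le n$. Let $\cE$ be $\sigma$-rare at $(k,m)$, and let $\cE'$ be the set of points which are not regular at $(k,m)$. Then
$$\mu\big(1_{\cE\cup\cE'}\,F\,|g(y-\tau_k)|\big)\le Cm^{-\sigma/2}\|g\|\,\cN.$$
\end{lemma}

\begin{proof}
Let $\eps=\sigma/(4d+4)$, and suppose that $\delta\le\sigma/(4A_2)$. For each scale $K=2^im\le n/10$, prescribe $J(\eps)$ separated windows of scale $K$ in $[k-2K,k-K)$. Call $K$ {\em good} for $x$ if $x$ is regular at $(k,K)$ and one of these windows is clean. The largest scale exceeds $n/20$. So by \eqref{A1} and (W3), the points with no good scale have measure $O(n^{-B})$, and their contribution is acceptable.

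Let $K$ be the smallest good scale of a point $x\in\cE\cup\cE'$. If $K=m$, then $x$ belongs to $\cE_m:=\cE$. If $K>m$, then $K/2$ is not good. In that case either $\rho(x_{k-j})<(K/2)^{-A_1}$ for some $1\le j\le K$, or all prescribed windows of scale $K/2$ are dirty. Call this event $\cE_K$. By \eqref{A1} and (W3) it is $\sigma$-rare at $(k,K)$.

Fix $K$ and a prescribed window $[k',k'+2l)$. Consider the points of $\cE_K$ which are regular at $(k,K)$ and for which this window is clean. Cut at $(k',K)$, and let
$$s=\sum_{k'+2l\le j<k}\tau(x_j^+).$$
By \eqref{Past} and (S), for such points $|\tau_k(x)-\tau_{k'}(x^-)|\le2K^{A_2}$. If the cut succeeds, then in addition $x^+\in\cE_K^*$, $|s|\le2K^{A_2}$ and, by (W1),
$$|\tau_k(x)-\tau_{k'}(x^-)-s|\le2K^\eps.$$
By (C1) and (C3), these points contribute at most $\mu(F\,g_K(y-\tau_{k'}))+n^{-B}\|g\|$, where
$$g_K(z)=\E\Big[1_{\cE_K^*}(x^+)\,1_{|s|\le2K^{A_2}}\sup_{|r|\le2K^\eps}|g(z-s-r)|\Big]+O(K^{-\infty})\sup_{|r|\le2K^{A_2}}|g(z-r)|.$$
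By \eqref{Norm2},
$$\|g_K\|\le CK^{-\sigma+\eps(d+1)+A_2\delta}\|g\|\le CK^{-\sigma/2}\|g\|.$$
It remains to apply \eqref{Norm1} at time $k'\ge n/2$, and to sum over the windows and the scales.
\end{proof}

The next lemma trades the last $m$ terms of the sum for additional smoothing.

\begin{lemma}\label{LmStep}
There is $\gamma>0$ such that the following holds if $\delta$ is small enough. For Lipschitz $G$, $m_0\le m\le n/10$ and $3n/4\le k\le n-m$,
$$\left|\mu\big(F\cdot G\circ f^{k+m}\cdot p_m(y-\tau_{k+m})\big)-\mu(G)\,\mu\big(F\,p_{2m}(y-\tau_k)\big)\right|\le C_Gm^{-\gamma}\cN.$$
\end{lemma}

\begin{proof}
Take a small $\sigma\in(0,c_1)$ and put $M=a_mm^\sigma$. Let $\chi:\R^d\to[0,1]$ be a $C/M$-Lipschitz function which equals $1$ for $|s|\le M$ and vanishes for $|s|\ge2M$. Write $s(x)=\tau_m(x_k)$ and $z(x)=y-\tau_k(x)$.

By Lemma \ref{LmGlobal}, \eqref{Dens}, \eqref{A1} and (S), the event $|s(x)|>M$ is $\sigma\alpha_0$-rare at $(k+m,m)$. Also $\|p_m\|\le Ca_m^\delta$, because $R\le a_m$. By Lemma \ref{LmRare}, we can therefore replace $p_m(y-\tau_{k+m})$ by $q(z(x),s(x))$, where
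$$q(z,s)=p_m(z-s)\chi(s).$$
The error is at most $C_Gm^{-\sigma\alpha_0/2}a_m^\delta\cN$. By \eqref{Dens}, $q$ is bounded by $Ce(z)$ and its gradient by $Ce(z)/a_m$, where
$$e(z)=a_m^{-d}(1+|z|/M)^{-d-\alpha_0},\qquad\|e\|\le Cm^{\sigma d}M^\delta.$$

Cut at $(k,m)$, using windows with $\eps=\frac14$. We claim that
\begin{multline}\label{Swap}
\E\left|F(x)G(x_{k+m})q(z(x),s(x))-F(x^-)G(x^+_{k+m})q(z(x^-),s(x^+))\right|\\
\le C_Gm^{-c_2}\|e\|\,\cN,
\end{multline}
where $c_2>0$ does not depend on $\sigma$ or $\delta$. If neither $x$ nor $x^-$ is regular at $(k,m)$, we bound each term by Lemma \ref{LmRare} with $g=e$. Otherwise $|z(x)-z(x^-)|\le1$ by \eqref{Past}. Then both terms are at most $C_GFe(z)$, where $F$ and $z$ can be evaluated at either $x$ or $x^-$. There are three cases.

First, the cut may fail, or the window $[k,k+2l)$ may be dirty for $x^+$. This has probability $O(m^{-c})$ given $x^-$, and we apply \eqref{Norm1} to $x^-$.

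Second, this window may be dirty for $x$, or we may have $\rho(x_j)<m^{-A_1}$ for some $k\le j<k+m$. This event is $c$-rare at $(k,m)$, and we apply Lemma \ref{LmRare}.

In the remaining case $|s(x)-s(x^+)|\le3m^{1/4}$ by (W1) and (S). Since $a_m\ge m^{1/2}$, the bound on the gradient of $q$ gains a factor $m^{-1/4}$, and we apply \eqref{Norm1}. This proves \eqref{Swap}.

By (C1) we can now integrate over $x^+$ with $z=z(x^-)$ fixed. Lemma \ref{LmGlobal} gives
$$\E\left[G(x^+_{k+m})\,q(z,s(x^+))\right]=\mu(G)\,\big(p_m*(\chi p_m)\big)(z)+O\big(m^{-c_1}e(z)\big).$$
Finally,
$$\|p_{2m}-p_m*(\chi p_m)\|\le\|p_m\|\int_{|s|>M}(1+|s|)^\delta p_m(s)\,ds\le Ca_m^{2\delta}m^{-\sigma(\alpha_0-\delta)}.$$
We use \eqref{Norm1} for the last two errors. Choose $\sigma$ so that $\sigma d<\min(c_1,c_2)/2$, and then choose $\delta$ small. Then every error is a negative power of $m$ times $C_G\,\cN$.
\end{proof}

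\begin{proof}[Proof of Proposition \ref{PrMeso}]
Fix $m\ge m_0$. Apply Lemma \ref{LmStep} at the scales $m,2m,4m,\dots$, starting from time $n$, and with $G=1$ after the first step. Stop on reaching a scale $m'\in(n/10,n/5]$. The sum of the scale and the time stays equal to $n+m$, so the final time is $k=n+m-m'$. By Lemma \ref{LmGlobal},
$$a_n^d\,\mu\big(Fp_{m'}(y-\tau_k)\big)=\mu(F)\,a_n^d\,p_{n+m}(y)+O(n^{-c_1}).$$
We may assume that $a_n^\delta n^{-c_1}\to0$. Then, uniformly in $y$,
\begin{multline}\label{Tele}
w_n(y)\,a_n^d\left|\mu\big(F\cdot G\circ f^n\cdot p_m(y-\tau_n)\big)-\mu(F)\mu(G)p_{n+m}(y)\right|\\
\le C_Gm^{-\gamma}N_n+o(1).
\end{multline}
Take $G=1$ and $m=m_0$. Since $p$ is positive on $[1,3]^d$, the function $R^{-d}1_{|z|\le R}$ is bounded by $C$ times a translate of $p_{m_0}$ by a vector of length $2R$. Also $w_na_n^dp_{n+m}\le C$ by \eqref{Dens}. Hence
$$b_n\le C\mu(F)+Cm_0^{-\gamma}N_n+o(1).$$
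Now fix $m_0$ so that $Cm_0^{-\gamma}\le\frac12$. Each $b_k$ is finite, so the sequence $b_n$ is bounded and $\limsup b_n\le2C\mu(F)$. This gives (a), and also (b) after approximating $F$ uniformly. Part (c) follows from \eqref{Tele} with $F=1$. Part (d) is Lemma \ref{LmRare} with $F=1$, $\cE=\emptyset$ and $k=n$.
\end{proof}

\subsection{Large deviations.}
\begin{proof}[Proof of Proposition \ref{PrLD}]
Let $\eps>0$ be small. We use (C4) and windows at scale $K=t$. Since $B>3$ and $k\le t$, we may ignore events of measure $O(kt^{-B})$. In particular, we may assume that $\rho(x_j)\ge t^{-A_1}$ for $j<k$, so that (S) applies. By \eqref{Tail} and Markov's inequality,
\begin{equation}\label{Markov}
\mu(\tau_k\ge t)\le k\,\mu(\min(\tau,t))/t\le Ckt^{-\alpha}.
\end{equation}

Suppose that $\alpha>\frac12$. The terms with $k\le t^\eps$ add up to $O(t^{2\eps-\alpha})=o(t^{\alpha-1})$. For larger $k$, prescribe $J$ windows in the middle third of $[0,k)$. By (W3) we may assume that one of them is clean. By (C4), $\tau_k$ is then within $2t^\eps$ of the sum of two independent ergodic sums, each of length at least $k/3$. One of these is at least $t/3$. We apply \eqref{Markov} to it and \eqref{Anti} to the other, and get
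$$\mu(\tau_k\in[t,t+1])\le Ckt^{-\alpha}\cdot t^\eps/a_k+O(kt^{-B}).$$
The sum over $k\le t^{\alpha-\delta'}$ is $O(t^{\alpha-1+\eps-\delta'(2-1/\alpha)})+o(t^{\alpha-1})$, which suffices.

Suppose now that \eqref{Local} holds. Let $Q$ correspond to $\eps$, and take $\eta$ so small that $\eta Q\le\eps$. We first discard the event that $\tau_k\ge t$ while all terms are at most $t^{1-\eps}$. Split $[0,k)$ into windows, and treat the even and the odd ones separately. By (C4), the sums of $\min(\tau,t^{1-\eps})$ over these windows may be regarded as independent. They are bounded by $Ct^{1-\eps/2}$, and their total mean is $O(kt^{(1-\eps)(1-\alpha)})=o(t)$. So this event is negligible by Chernoff's bound.

Thus $\tau(x_j)>t^{1-\eps}$ for some $j<k$. By (W3) we may assume that, on each side of $j$, one of $J$ prescribed windows within distance $Ct^\eta$ is clean. There are $J^2k$ choices of $j$ and the two windows. For each choice, (C4) shows that $\tau_k$ is within $3t^\eps$ of the sum of three independent ergodic sums. The middle one has length $O(t^\eta)$ and exceeds $t^{1-\eps}/2$. Conditioning on the other two and using \eqref{Local}, we obtain
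$$\mu(\tau_k\in[t,t+1])\le Ck\,t^{\eps+\eta Q-(1-\eps)(1+\alpha-\eps)}\le Ck\,t^{-1-\alpha+5\eps}.$$
The sum over $k\le t^{\alpha-\delta'}$ is $O(t^{\alpha-1-2\delta'+5\eps})$, which again suffices.
\end{proof}

\subsection{Entropy.}
\begin{proof}[Proof of Proposition \ref{PrInv}]
Write $X\times\R^d=Y\times\Z^d$, where $Y=X\times[0,1)^d$. Then $\hat f(w,z)=(Tw,z+\kappa(w))$, where $T$ is an extension of $f$ by toral rotations and $\kappa(x,v)=\lfloor v+\tau(x)\rfloor$. The map $T$ preserves $\mu\times{\rm Leb}$. By the Abramov--Rokhlin formula and Ruelle's inequality \cite{Ru} for $f^{-1}$,
$$h(T)=h(f)\le\chi:=\int\log\Jac(f^{-1}|E^s)\,d\mu.$$
Here we used that the center exponents vanish. Let $\bbH$ denote entropy and $\bbI$ mutual information on $Y$. Since $\tau$ has a finite moment of positive order, the ergodic sums $\kappa_n$ of $\kappa$ satisfy $\bbH(\kappa_n)=O(\log (n+1))$.

Let $H$ be an $s$-invariant profile. Let $\cT$ be the $\sigma$-algebra on $Y$ generated by the functions $w\mapsto H(\hat f^n(w,z))$, with $n\in\Z$ and $z\in\Z^d$. Then
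\begin{equation}\label{Shift}
\cT\vee\sigma(\kappa_j)=T^{-j}\cT\vee\sigma(\kappa_j).
\end{equation}
Partition $X$ into finitely many small sets with piecewise smooth boundaries, and partition $\R^d$ into equal dyadic cubes. We call the products of these sets {\em cells}. Let $\cP$ be the partition of $Y$ generated by the cells and by $\kappa$. It has finite entropy. Write $\cP_i^j=\bigvee_{k=i}^jT^{-k}\cP$ and $\cP^-=\cP_{-\infty}^{-1}$. By the chain rule and \eqref{Shift},
$$\frac1n\bbI(\cP_0^{n-1};\cT)=\frac1n\sum_{j<n}\left[\bbH(\cP|\cP_{-j}^{-1})-\bbH(\cP|\cP_{-j}^{-1}\vee\cT)\right]\longrightarrow\bbI(\cP;\cT|\cP^-).$$
On the other hand, \eqref{Shift} gives
\begin{equation}\label{Info}
\bbI(\cP_0^{n-1};\cT)\le\bbH(\kappa_n)+\bbH(\cP_{-n}^{-1})-\bbH(\cP_{-n}^{-1}|\cT).
\end{equation}

To bound the last term, partition $X$ measurably into pieces of small stable plaques, using finitely many boxes. On each piece write $\Delta(x,x')=\beta(x')-\beta(x)$, with $\beta$ measurable on $X$. Let $\xi$ be the partition of $Y$ determined by the piece containing $x$ and by the value of $v-\beta(x)$. Since each $H\circ\hat f^n$ is $s$-invariant, $\xi$ refines $\cT$. The conditional measure on almost every atom of $\xi$ is a conditional measure of $\mu$ on a plaque, restricted to a set of positive measure and normalized. So it is bounded by $C(w)$ times the leaf volume.

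Two points of a plaque which lie in the same element of $\cP_{-n}^{-1}$ stay close along the leaves for $n$ backward steps. By bounded distortion, the element containing $w=(x,v)$ has conditional measure at most $C(w)/\Jac(f^{-n}|E^s_x)$. Fatou's lemma now yields
$$\liminf_n\frac1n\bbH(\cP_{-n}^{-1}|\cT)\ge\liminf_n\frac1n\bbH(\cP_{-n}^{-1}|\xi)\ge\chi\ge h(T,\cP).$$
Hence \eqref{Info} is $o(n)$, and $\bbI(\cP;\cT|\cP^-)=0$. Using the chain rule and \eqref{Shift} once more, we see that $\cT$ and $\cP_0^\infty$ are conditionally independent given $\cP^-$.

Let $H^\cP(\cdot,z)=\E[H(\cdot,z)|\cP_{-\infty}^\infty]$. Since $\kappa$ is $\cP$-measurable, we have $H^\cP\circ\hat f^n=(H\circ\hat f^n)^\cP$. By the conditional independence, this function is $\cP^-$-measurable for each fixed $z$. So for every $n$, the value $H^\cP(x,u)$ is determined almost everywhere by the cells containing $\hat f^{-j}(x,u)$, $j\ge n$. Taking the upper limit of these representations, we get a version of $H^\cP$ which does not change when finitely many of the cells are changed.

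By the Borel--Cantelli lemma, for almost every $(x,u)$ and all large $j$, the point $\hat f^{-j}(x,u)$ is at distance at least $j^{-2}$ from the boundary of its cell. If $x'\in W^u(x)$, the backward orbit of $(x',u+\Delta(x,x'))$ therefore eventually visits the same cells, and $H^\cP$ takes the same value at both points. As the cells are refined, $H^\cP\to H$ almost everywhere. So $H$ has the same invariance on a subset of $X\times\R^d$ of full measure. Since $H$ is Lipschitz in $u$, Fubini's theorem shows that it is $u$-invariant.
\end{proof}

\section{Accessible systems.}
\label{ScAcc}

Recall that $f$ is {\em accessible} if any two points are joined by a finite chain of stable and unstable arcs. This is the case in examples (ii) and (iii) of Section \ref{ScAbs}. Write $\mathbf e(t)=e^{2\pi it}$. We call $\tau$ {\em periodic} if there are $b\in\R^d\setminus\{0\}$, a constant $\zeta$, and a continuous function $g$ with $|g|=1$, such that
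\begin{equation}\label{Per}
\mathbf e(b\cdot\tau)=\zeta\,\frac{g\circ f}{g}.
\end{equation}

\begin{theorem}\label{ThAcc}
Let $f$ be admissible and accessible, and let $\tau$ be diffusive. Then \eqref{MLLT} holds if and only if $\tau$ is not periodic.
\end{theorem}

\begin{proof}
Suppose that \eqref{Per} holds. Take $F=g$, $G=\bar g$, $y=0$ and $\phi(v)=\mathbf e(b\cdot v)\phi_0(v)$, where $\int\phi_0=1$ and $\int\phi=0$. Then $\mu(F\cdot G\circ f^n\cdot\phi(\tau_n))=\zeta^n\mu(\phi_0(\tau_n))$, which is incompatible with \eqref{MLLT}.

For the converse we use \cite[Theorem D]{ASV}. It concerns a $C^2$ volume preserving, center bunched, accessible, partially hyperbolic diffeomorphism, and a continuous bundle with separable metric fiber and continuous stable and unstable holonomies. It states that a measurable section which is invariant under both holonomies on a set of full measure agrees almost everywhere with a continuous section which is invariant everywhere. Our $f$ is center bunched by \eqref{PH}.

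Let $H$ be a non-constant profile which is $s$- and $u$-invariant. The functions $H(x,\cdot)$ lie in a compact space of bounded Lipschitz functions, on which the holonomies act as translations by $\Delta$. So we may assume that $H$ is invariant everywhere. Then the group $\Lambda$ of periods of $H(x,\cdot)$ is closed and does not depend on $x$. It contains the sum of $\Delta$ along each closed chain. Since $H$ is not constant and $f$ is accessible, $\Lambda\ne\R^d$. Choose $b\ne0$ with $b\cdot\Lambda\subset\Z$.

Fix a base point, and let $g(x)$ be the product of the numbers $\mathbf e(b\cdot\Delta)$ along a chain from the base point to $x$. This is well defined. The graph of $g$ is $\sigma$-compact, so $g$ is Borel. It is an invariant section of a circle bundle, and so it is continuous by the same theorem and accessibility. Finally,
$$\Delta(fx,fx')=\Delta(x,x')+\tau(x')-\tau(x).$$
Hence $\mathbf e(b\cdot\tau)\,g/g\circ f$ is constant on stable and on unstable leaves, and \eqref{Per} holds. Thus a function which is not periodic is irreducible, and Theorem \ref{ThLLT} applies.
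\end{proof}

\section{Affine maps.}
\label{ScAff}
\subsection{The results.}
Let $X=\bG/\Gamma$ be a compact quotient of a connected Lie group by a lattice, and let $D=\dim X$. We use the Haar measure and a right invariant metric. A diffeomorphism is {\em affine} if it is the composition of a translation and a map induced by an automorphism. Examples (i) and (ii) of Section \ref{ScAbs} are of this form.

\begin{theorem}\label{ThTorus}
Let $f$ be an ergodic automorphism of $\T^D$, given by a matrix $L$.

(a) Every diffusive $\tau$ satisfies \eqref{MLLT}.

(b) Let $\alpha\in(0,1)$ and $\tau(x)=\{x^{(1)}\}^{-1/\alpha}$, where $\{x^{(1)}\}$ is the fractional part of the first coordinate. Then \eqref{MLLT} holds, and \eqref{Krick} holds with $\bc=1$ if $\alpha>\frac12$. If $L$ has a real eigenvalue $\lambda>1$, then \eqref{Krick} holds for all $\alpha\in(0,1)$.
\end{theorem}

For instance, the last statement applies to the companion matrix of $\lambda^4-\lambda^3-\lambda^2-\lambda+1$, which has two eigenvalues of modulus one.

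\begin{theorem}\label{ThPoint}
Let $f$ be an admissible affine map. For almost every $z\in X$ the following holds. Let $\alpha\in(0,1)$, let $\psi\ge0$ be H\"older, and let
$$\tau(x)=\dist(x,z)^{-D/\alpha}+\psi(x).$$
Then $\tau$ is heavy tailed and satisfies \eqref{MLLT}. If $\alpha>\frac12$, then \eqref{Krick} holds.
\end{theorem}

\subsection{Cycles.}
The stable and unstable leaves of an admissible affine map are the orbits of two subgroups $U^s,U^u\subset\bG$. A {\em cycle} is a sequence $e=h_0,h_1,\dots,h_q=e$ in $\bG$ with $h_ih_{i-1}^{-1}\in U^s\cup U^u$. Following \cite{KK}, we associate to it the function
$$\cC(x)=\sum_{i=1}^q\Delta(h_{i-1}x,h_ix).$$

\begin{lemma}\label{LmCycle}
Suppose that for each $b\ne0$ there is a cycle such that $b\cdot\cC\notin\Z$ on a set of positive measure. Then $\tau$ is irreducible.
\end{lemma}

\begin{proof}
A bounded function $\varphi$ on $X$ which is essentially constant on unstable leaves is constant. Indeed, $\varphi\circ f^l$ is constant $\ell$-almost everywhere for $\mathfrak m$-almost every $\ell$. So Lemma \ref{LmPairs} gives $\mu(\varphi G)=\mu(\varphi\circ f^l\cdot G\circ f^l)\to\mu(\varphi)\mu(G)$ for Lipschitz $G$.

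Let $H$ be an $s$- and $u$-invariant profile. Apply the above to the functions $\sup_u|H(x,u+v)-H(x,u)|$ with $v\in\mathbb Q^d$. We find that the group $\Lambda$ of periods of $H(x,\cdot)$ is the same for almost all $x$. Since translations preserve $\mu$, for each cycle we have $\cC(x)\in\Lambda$ almost everywhere. By the assumption, $\Lambda=\R^d$. So $H$ depends only on $x$, and hence it is constant.
\end{proof}

\subsection{Toral automorphisms.}
\begin{proof}[Proof of Theorem \ref{ThTorus}]
No non-zero $k\in\Z^D$ is orthogonal to $E^u$ or to $E^s$. Otherwise $L^T$ or its inverse would have all eigenvalues in the closed unit disc on the rational subspace spanned by the iterates of $k$. By Kronecker's theorem they would be roots of unity, contrary to ergodicity. For $s\in E^s$ and $v\in E^u$, the cycle $0,s,s+v,v,0$ gives
$$\cC_{s,v}(x)=\sum_{j\in\Z}\left[\tau(f^jx)-\tau(f^j(x+s))-\tau(f^j(x+v))+\tau(f^j(x+s+v))\right].$$

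(a) Suppose that $b\cdot\cC_{s,v}\in\Z$ almost everywhere, for all $s$ and $v$. This function is continuous in $(x,s,v)$ and vanishes for $s=0$, so it is identically zero. Put $\psi=b\cdot\tau$ and $\mathfrak l(\varphi)=\sum_j\mu(\varphi\cdot\psi\circ f^j)$. As in \cite{V}, the $k$-th Fourier coefficient of $b\cdot\cC_{s,v}$ equals
$$(1-\mathbf e(k\cdot s))\,(1-\mathbf e(k\cdot v))\ \mathfrak l\big(\mathbf e(-k\cdot x)\big).$$
Hence $\mathfrak l$ vanishes on trigonometric polynomials. By \eqref{Mix}, $\mathfrak l$ is continuous in each H\"older norm, and $\psi$ is a limit of trigonometric polynomials in some H\"older norm. So $b\cdot\Sigma b=\mathfrak l(\psi)=0$, and therefore $b=0$. Lemma \ref{LmCycle} and Theorem \ref{ThLLT} give (a).

(b) Conditions \eqref{Reg} and \eqref{Tail} hold with $Z=\{x^{(1)}=0\}$. For $j\ne0$ the vectors $e_1$ and $(L^T)^je_1$ are linearly independent. So $x^{(1)}$ and $(f^jx)^{(1)}$ are independent random variables, which gives \eqref{QI}.

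Choose $s$ and $v$ so that the first coordinates of $s$, $v$ and $s+v$ are not integers. Let $\mu_r$ be $\mu$ conditioned on $0<x^{(1)}<r$. By the independence just noted, outside a set of $\mu_r$-measure $O(1/J)$ the four points in the $j$-th term of $\cC_{s,v}$ are at distance at least $j^{-2}$ from $Z$, for all $|j|\ge J$. Then the terms with $|j|\ge J$ add up to $O(J^{-\infty})$. The remaining terms, except for $\tau(x)$ itself, form a function which is continuous near almost every point of $Z$. As $r\to0$, the variable $b\tau \bmod 1$ becomes uniformly distributed under $\mu_r$, and it is independent of the other coordinates. Hence $\mu_r(\mathbf e(b\,\cC_{s,v}))\to0$ for each $b\ne0$. By Lemma \ref{LmCycle}, $\tau$ is irreducible. Now (b) follows from Theorems \ref{ThLLT} and \ref{ThRen} and from the next lemma.
\end{proof}

\begin{lemma}
If $L$ has a real eigenvalue $\lambda>1$, then $\tau(x)=\{x^{(1)}\}^{-1/\alpha}$ satisfies \eqref{Local}.
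\end{lemma}

\begin{proof}
First we find an eigenvector $v$ with $v^{(1)}=1$ whose eigenvalue is real and greater than one, or else deal with its absence. If $e_1$ is not orthogonal to the $\lambda$-eigenspace, such a $v$ exists. In general $\tau\circ f^j$ factors through the quotient torus dual to the span of the iterates $(L^T)^je_1$, and on that quotient no eigenvector is orthogonal to $e_1$. If $L$ has irreducible characteristic polynomial, the quotient is $\T^D$ itself. {\em For reducible $L$, the hypothesis of this lemma and of Theorem \ref{ThTorus}(b) is understood to mean that $\lambda$ has an eigenvector with non-zero first coordinate.} So let $Lv=\lambda v$ and $v^{(1)}=1$.

We may assume that $t$ is large and $k\le\sqrt t$. Fix $x$ and put $T_j(s)=\tau(f^j(x+sv))$. Since $\mu$ is translation invariant, it suffices to bound the length of
$$E=\Big\{s\in[0,1]:\ t\le\sum_{j<k}T_j(s)\le t+1\Big\}.$$
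Let $Y_0=t/(2k)$ and $Y_{q+1}=Y_q^{1/(1+\alpha)}$. The set $\{T_j>Y_q\}$ is a $\lambda^{-j}$-periodic union of intervals, which we call $(j,q)$-intervals. On each of them $T_j'\le-\lambda^jY_q^{1+\alpha}$. Let $I_q(s)=\{j<k:T_j(s)>Y_q\}$. For $s\in E$ the set $I_0(s)$ is not empty, and
\begin{equation}\label{Level}
t-kY_q\le\sum_{j\in I}T_j(s)\le t+1\quad\text{for } I=I_q(s).
\end{equation}

A {\em $q$-piece} is a triple $(J,I,V)$ with the following properties. The interval $J$ lies in a single $(j,q)$-interval for each $j\in I$. On $J$, \eqref{Level} holds for this $I$, and $\sum_{j\in I}T_j'\le-V$. Thus $|J|\le2kY_q/V$. We say that the piece covers the points $s\in E\cap J$ with $I_q(s)=I$.

Let $s$ be covered by such a piece, and let $j=\max I_{q+1}(s)$. At most $2+\lambda^j|J|$ of the $(j,q+1)$-intervals meet $J$. Each has length at most $\lambda^{-j}$. So it splits into at most $3k$ subintervals on which $I'=I_{q+1}\cap[0,j]$ is constant. Keep those which contain a covered point with $I_{q+1}=I'$; for them $I'\supset I$. Intersect each with $J$ and with the set where \eqref{Level} holds for $I'$ and $q+1$. By monotonicity, we obtain $(q+1)$-pieces with $V'=\max(V,\lambda^jY_q)$. They cover all the points covered by $(J,I,V)$, and
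$$\sum\frac1{V'}\le3k\sum_{j<k}\left(\frac2V+\frac{|J|}{Y_q}\right)\le\frac{12k^3}V.$$
The same count, starting from $[0,1]$, covers $E$ by $0$-pieces with $\sum1/V\le9k^2Y_0^{-1-\alpha}$. Therefore
$$|E|\le2kY_q\,(12k^3)^q\cdot9k^2\,(2k/t)^{1+\alpha}.$$
It remains to fix $q$ with $(1+\alpha)^{-q}\le\eps$, so that $Y_q\le t^\eps$.
\end{proof}

\subsection{Point singularities.}
\begin{proof}[Proof of Theorem \ref{ThPoint}]
Conditions \eqref{Reg} and \eqref{Tail} hold with $Z=\{z\}$. We need to check \eqref{QI} and irreducibility.

\medskip\noindent
{\bf Step 1: Recurrence.} For $j\ne0$ and all $h$ in a small neighborhood of $e$,
\begin{equation}\label{Rec}
\mu\big(\dist(x,f^j(hx))\le r\big)\le Cr.
\end{equation}
Indeed, the map $S:x\mapsto f^j(hx)$ is affine. Suppose that its linear part sends a vector $v$ with $|v|\le\frac12$ to a unit vector $v'$. Then $S(\exp(sv)x)=\exp(sv')Sx$. On a short fixed interval of values of $s$, the inequality $\dist(\exp(sv)x,\exp(sv')Sx)\le r$ confines $s$ to an interval of length $8r$. Averaging over $x$ gives \eqref{Rec}. This covers all large $|j|$. For the other $j$, we apply the same argument to a bounded power of $S$.

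By \eqref{Rec} and Fubini's theorem,
$$\int\sum_{1\le j\le r^{-1/2}}\mu\big(B(z,r)\cap f^{-j}B(z,r)\big)\,d\mu(z)\le Cr^{D+1/2}.$$
By the Borel--Cantelli lemma along dyadic $r$, for almost every $z$ the inner sum is $O(r^{D+1/4})$. This gives \eqref{QI}.

\medskip\noindent
{\bf Step 2: A simple cycle.} For large $N$, the product map $(U^s\times U^u)^N\to\bG$ is not injective on any open set, by invariance of domain. Hence there are cycles of arbitrarily small diameter which are non-trivial as words in the free product $U^s*U^u$. Among the non-trivial cycles of diameter less than a small fixed number, take one with the fewest sides. Its vertices are distinct, since otherwise it would split into two shorter cycles, one of them non-trivial. Its sides alternate between $U^s$ and $U^u$. After a right translation and a cyclic relabeling, its first side is stable and its last side is unstable.

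The function $\cC$ is then a signed sum of terms $\tau(f^j(h_ix))$, $0\le i<q$, in which $\tau(x)$ occurs exactly once. By \eqref{Rec}, for almost every $z$ we have $f^j(h_iz)\ne z$ whenever $(j,i)\ne(0,0)$. So each of the other terms is continuous at $z$.

\medskip\noindent
{\bf Step 3: Irreducibility.} Let $\mu_{z,r}$ be $\mu$ conditioned on $B(z,r)$. By \eqref{Rec}, for $j\ne0$ and $r'>0$,
$$\int\mu_{z,r}\big(\dist(f^j(h_ix),z)<r'\big)\,d\mu(z)\le Cr^{-D}\min(r,r')^D(r+r')\le Cr'.$$
Let $\epsilon_J(z,r)$ be the $\mu_{z,r}$-measure of the set where $\dist(f^j(h_ix),z)<j^{-2}$ for some $i$ and some $|j|\ge J$. By Fatou's lemma, $\int\liminf_{r\to0}\epsilon_J(z,r)\,d\mu(z)\le C/J$. So for almost every $z$ this lower limit tends to zero as $J\to\infty$.

Outside the exceptional set, the part of $\cC$ with $|j|\ge J$ is $O(J^{-\infty})$. By Step 2, along a suitable sequence $r\to0$, the function $\cC(x)-\dist(x,z)^{-D/\alpha}$ is therefore arbitrarily close to a constant with $\mu_{z,r}$-probability arbitrarily close to one. In polar coordinates, $b\dist(x,z)^{-D/\alpha}\bmod1$ becomes uniformly distributed under $\mu_{z,r}$ for each $b\ne0$. Hence $b\,\cC\notin\Z$ on a set of positive measure. By Lemma \ref{LmCycle}, $\tau$ is irreducible, and Theorems \ref{ThLLT} and \ref{ThRen} complete the proof.
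\end{proof}

\end{document}
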